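\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\h}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rs}{\hat{\mathbb{C}}}
\newcommand{\PSL}{\operatorname{PSL}(2,\mathbb{C})}
\newcommand{\SL}{\operatorname{SL}(2,\mathbb{C})}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Levi}{\operatorname{Levi}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\ML}{\mathscr{ML}}
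\newcommand{\PML}{\mathscr{PML}}
\newcommand{\sm}{\setminus}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}

\begin{document}

\title[Grafting with arbitrary holonomy]{$2\pi$-grafting and complex projective structures with arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Grafting Conjecture of Gallo, Kapovich and Marden in every genus $g\ge 2$ and for every holonomy representation. More strongly, any two complex projective structures with the same holonomy can be grafted to a common structure. Moreover, graftings alone lead from any given structure to all structures with its holonomy whose bending laminations lie in an open dense subset of $\PML$. The proof rests on two connectivity theorems, one for realizable geodesic laminations and one for the superlevel sets of the harmonic map energy on Teichm\"uller space.
\end{abstract}

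\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{(complex) projective structure} on a closed oriented surface $S$ of genus $g\ge2$ is given by an immersion $\tilde S\to\rs$, the \emph{developing map}, that is equivariant under a homomorphism $\rho\colon\pi_1(S)\to\PSL$, the \emph{holonomy}. We write $\PP_\rho$ for the set of marked projective structures with holonomy $\rho$. Gallo, Kapovich and Marden \cite{GKM} showed that $\PP_\rho$ is nonempty exactly when $\rho$ is nonelementary and lifts to $\SL$. It is then an infinite discrete set, and the problem of describing it goes back to Hejhal \cite{Hejhal}.

One moves inside $\PP_\rho$ by \emph{($2\pi$-)grafting}, which inserts a projective cylinder along an admissible loop (\S\ref{s:grafting}). The following is \cite[Problem 12.1.2]{GKM}.

\begin{question}[Grafting Conjecture]\label{q}
Are any two structures in $\PP_\rho$ related by finitely many graftings and ungraftings?
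\end{question}

For quasifuchsian $\rho$, Goldman \cite{Goldman} showed that every structure is a grafting of the uniformizing one, and Ito \cite{Ito} showed that any two have a common grafting; see also \cite{CDF}. Baba treated fuchsian Schottky holonomy in \cite{Baba12}. In \cite{Baba15} he answered Question \ref{q} for arbitrary $\rho$ when the two bending laminations are close. In \cite{Baba17} he answered it when every nontrivial element of $\pi_1(S)$ has loxodromic image. This last condition holds almost everywhere. It fails as soon as $\rho$ has a kernel, a parabolic or an elliptic, and in particular for every nonfuchsian real representation. An analogue for the thrice-punctured sphere is proved in \cite{BBCR}.

\subsection{Global characterization of $\PP_\rho$}
We answer Question \ref{q} with no restriction on the genus or the holonomy. Call a structure a \emph{descendant} of $C$ if it is obtained from $C$ by finitely many graftings along loops, with no ungrafting.

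\begin{mainthm}\label{A}
Let $C$ and $C'$ be projective structures on $S$ with the same holonomy. Then there is an admissible weighted multiloop $M$ on $C'$ such that $\Gr_M(C')$ is a descendant of $C$:
$$C\xrightarrow{\ \Gr_{c_1}\ }C_1\xrightarrow{\ \Gr_{c_2}\ }\cdots\xrightarrow{\ \Gr_{c_n}\ }C_n\xleftarrow{\ \Gr_M\ }C'.$$
\end{mainthm}

For most $C'$ the last arrow is unnecessary. We write $C'\cong(\tau',L')\in\TT\times\ML$ for Thurston coordinates.

\begin{mainthm}\label{B}
For every $C\in\PP_\rho$ there is an open dense set $U\subset\PML$ such that every $C'\cong(\tau',L')$ in $\PP_\rho$ with $[L']\in U$ is a descendant of $C$.
\end{mainthm}

Thus, in an open dense set of directions, an arbitrary structure plays the part that the uniformizing structure plays in Goldman's theorem.

\subsection{Realizable laminations}
A geodesic lamination is \emph{complete} if it is maximal and is a Hausdorff limit of multiloops. Let $\RR_\rho$ be the space of complete laminations realized by $\rho$-equivariant pleated surfaces, with the Hausdorff topology. Two of them differ by a \emph{flip} if one is obtained from the other by changing the diagonals of some disjoint ideal quadrilaterals. A \emph{coloring} is a locally constant function $\RR_\rho\to\{0,1\}$ that is invariant under flips between members of $\RR_\rho$.

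\begin{mainthm}\label{Cthm}
If $\rho$ is nonelementary and lifts to $\SL$, then every coloring of $\RR_\rho$ is constant.
\end{mainthm}

In the setting of \cite{Baba17}, every lamination with finitely many leaves is realizable, and one can travel along any path in the pants graph. For general $\rho$, each nonloxodromic loop and each leaf with collapsed endpoints gives a wall of codimension one in $\PML$, and one has to find a way around all of these walls. For discrete groups, a result of a similar kind is Lecuire's theorem that the doubly incompressible laminations form a connected set \cite{Lecuire}.

\subsection{Energy}
The way around is found by complex analysis. For a point $X$ of the Teichm\"uller space $\TT$, let $E(X)$ be the energy of the $\rho$-equivariant harmonic map $\tilde X\to\h^3$.

\begin{mainthm}\label{D}
If $\rho$ is nonelementary, then $\{X\in\TT: E(X)>R\}$ is connected for every $R$.
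\end{mainthm}

No properness of $E$ is assumed.

\subsection{Outline of the proofs}
\emph{Theorem \ref{D}} (\S\ref{s:energy}). Toledo \cite{Toledo} proved that $E$ is plurisubharmonic. As in the proof of the Lefschetz theorem by Andreotti and Frankel \cite{AF}, a critical point at which the Levi form has two positive directions cannot be a mountain pass. We find two such directions also for passes that escape to the boundary of moduli space.

\emph{Theorem \ref{Cthm}} (\S\S\ref{s:ext}--\ref{s:colors}). We first show that all members of $\RR_\rho$ that spiral onto a given loxodromic loop have one color, which we assign to the loop. Disjoint loops have the same color, and so do two loops whose traces are large compared with their intersection number. This lets us color the points of $\TT$ of large energy in a locally constant way, and Theorem \ref{D} finishes the proof.

\emph{Theorems \ref{A} and \ref{B}} (\S\ref{s:main}). Here we follow the strategy of \cite{Baba17}. Iterated grafting moves the bending lamination close to any admissible loop, and afterwards the loops near an adjacent lamination are admissible. The laminations that can be reached in this way define a coloring. The results of \cite{Baba15, Baba17} that we use are stated in \S\ref{s:main}.

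\section{Conventions and notation}

\begin{itemize}
\item A \emph{loop} is an essential simple closed curve, and $D_c$ is the Dehn twist about the loop $c$. Laminations are geodesic for a fixed hyperbolic metric, and they converge in the Hausdorff topology.
\item The representation $\rho$ is nonelementary: it fixes no point of $\h^3\cup\rs$ and preserves no pair of points of $\rs$. Outside \S\ref{s:energy} it lifts to $\SL$, and traces refer to a fixed lift.
\item A loop $c$ is \emph{loxodromic} if $\rho(c)$ is. We write $\ell_\rho(c)$ for the translation length of $\rho(c)$, and $\ell_X(c)$ for the length of $c$ on $X\in\TT$.
\item Disjoint arcs or loops on a connected surface are \emph{independent} if the complement of their union is connected.
\end{itemize}

\section{Preliminaries}

\subsection{Grafting and Thurston coordinates}\label{s:grafting}
(See \cite[\S3]{Baba15}.) A loop $c$ on a projective surface $C$ is \emph{admissible} if it is loxodromic and the developing map is injective on a lift of $c$. It then embeds in the Hopf torus of $\rho(c)$. Cutting both surfaces along $c$ and gluing them crosswise gives a structure $\Gr_c(C)$ with the same holonomy. A grafting along a weighted multiloop is a composition of such graftings. The Thurston coordinates $(\tau,L)$ of $C$ are the hyperbolic metric and the bending lamination of the equivariant locally convex pleated surface associated with $C$.

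\subsection{Complete laminations}\label{s:complete}
(See \cite[\S8]{Thurston}.) The limits of multiloops are the \emph{chain recurrent} laminations. A complete lamination is a limit of nonseparating loops, and also of minimal maximal measured laminations. The support of any measured lamination lies in a complete lamination. If $\lam$ is maximal, $\nu_i\to\lam$ and $\nu_i\subset\lam_i$, then $\lam_i\to\lam$.

A \emph{crown} of a complementary region is a cycle of noncompact boundary leaves, consecutive leaves being asymptotic in a \emph{spike}. An \emph{arc} in the region is a simple geodesic from a spike to a spike. If the lamination is oriented, a spike is \emph{positive} or \emph{negative} according as its sides point into it or out of it. We use two consequences of the description of chain recurrence by closed train paths.
\begin{itemize}
\item[(C1)] Let $\nu$ be connected, oriented and chain recurrent. Adding an arc between spikes of opposite signs preserves these properties. Adding finitely many disjoint arcs, among which one joins two positive spikes and one joins two negative spikes, gives a chain recurrent lamination.
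\item[(C2)] Adding finitely many disjoint arcs to a minimal nonorientable lamination gives a chain recurrent lamination.
\end{itemize}

\subsection{Realizable laminations and labels}
Fix a $\rho$-equivariant Lipschitz map $\tilde S\to\h^3$. A lamination is \emph{realizable} if this map takes the lifts of its leaves to quasigeodesics with uniform constants. For a maximal lamination this is equivalent to the existence of an equivariant pleated surface taking its leaves to geodesics; see \cite[\S I.5.3]{CEG} and, for nondiscrete $\rho$, \cite{Bonahon} and \cite[\S3]{MMMZ}.

Each endpoint of a lifted leaf, and so each lifted spike, receives a \emph{label} in $\rs$, namely the endpoint of the image ray. Labels are equivariant. An arc is \emph{good} if the two ends of a lift have distinct labels, and \emph{bad} otherwise. If one side of an ideal triangle is good, then so is another. The stability of quasigeodesics gives the following.
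\begin{itemize}
\item[(R1)] All laminations near a realizable one are realizable, with common constants. Labels depend continuously on the leaf, and in fact in a locally H\"older way.
\item[(R2)] A loop is realizable if and only if it is loxodromic. Adding to a realizable lamination finitely many leaves asymptotic to it gives a realizable lamination if and only if they are all good.
\end{itemize}

\subsection{Traces}\label{s:traces}
A family of $\SL$-characters of a group $\langle x_1,\dots,x_n\rangle$ is bounded if and only if the traces of all $x_i$ and all $x_ix_j$ are bounded, since the ring of trace functions is integral over the ring that these generate (see \cite[\S2.2]{BGMW}). Irreducible representations with bounded characters can be conjugated into a compact set.

The group of a compact surface of positive genus with at most two boundary components is generated by based loops that cross pairwise at the base point only. So boundedness of characters of such a surface can be tested on finitely many nonseparating loops, which we call \emph{test loops}.

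\begin{lemma}\label{pair}
Cut $S$ along a nonempty collection of disjoint loxodromic loops. Then the holonomy of some piece preserves no pair of points of $\rs$.
\end{lemma}

\begin{proof}
An invariant pair of a piece consists of the fixed points of each of its boundary loops. If all pieces had one, then adjacent lifts of pieces would have the same pair, and $\rho$ would preserve it.
\end{proof}

\begin{lemma}\label{unbounded}
Let $W\subset S$ be a subsurface of positive genus with one or two boundary components, all loxodromic. Then some nonseparating loop of $W$ is loxodromic. The traces of such loops are unbounded unless $\rho(\pi_1W)$ preserves a pair of points.
\end{lemma}

\begin{proof}
Suppose that the nonseparating loops of $W$ have bounded traces. Then the character of $\rho|\pi_1W$ has a bounded mapping class group orbit. By \cite[Theorem C]{BGMW}, such a character in positive genus is either unitary or \emph{special dihedral}. The latter means that it is irreducible, preserves a pair of points, and is diagonal on the complement of some nonseparating loop $c$. Ours is not unitary. Take a pair of pants in $W\sm c$ bounded by $c$, a component of $\partial W$, and a nonseparating loop $c'$. Its holonomy is diagonal, so $c$ or $c'$ is loxodromic.
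\end{proof}

\subsection{Genus two}\label{s:two}
Let $g=2$. The hyperelliptic involution $\iota$ preserves every loop. Hence it preserves every chain recurrent lamination and every $\SL$-character. So $\rho$ extends to the group generated by the lifts of $\iota$, and labels are equivariant under this group.

A lift of $\iota$ with a fixed point is sent to a \emph{half-turn}, that is, an element of order exactly two. Indeed, conjugation by this lift inverts a generating set of $\pi_1(S)$. If its image were trivial, then these generators would be sent to matrices equal to their inverses, that is, to $\pm I$. This is the only essential use of the lift to $\SL$.

\section{Superlevel sets of the energy}\label{s:energy}

For $X\in\TT$ there is a unique equivariant harmonic map $f\colon\tilde X\to\h^3$ \cite{Donaldson}. Its energy $E(X)=2\int|f_z|^2$ is a smooth positive function of $X$. Let $\Phi=(f_z\cdot f_z)\,dz^2$ be its Hopf differential, and $\|\Phi\|=\int|\Phi|$. For a function $F$ on $\TT$ and a Beltrami differential $\mu$, put $\Levi_F(\mu)=\partial_t\partial_{\bar t}F(X_{t\mu})|_{t=0}$. Derivatives on $\TT$ are measured in the Teichm\"uller norm.

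\begin{lemma}\label{variation}
\begin{itemize}
\item[(i)] $dE(\mu)=-4\Re\int\Phi\mu$.
\item[(ii)] The energy of $f$ on a subset $A\subset X$ is at most $\Area(A)+2\|\Phi\|$.
\item[(iii)] There is a section $W$ of $f^*T\h^3\otimes\C$ such that
$$\Levi_E(\mu)=4\int\big(|\nabla_{\bar z}W-\mu f_z|^2+|W\wedge f_z|^2\big)\le4\int|\mu f_z|^2.$$
\end{itemize}
\end{lemma}

\begin{proof}
The energy of an equivariant map $u$ on $X_{t\mu}$ is
$$2\int\frac{|u_{\bar z}-t\mu u_z|^2}{1-|t\mu|^2},$$
which gives (i). Part (iii) is Toledo's computation \cite{Toledo}. For $u=\exp_f(tW+\bar t\,\overline W)$, the coefficient of $t\bar t$ in this energy is
$$2I(W)-8\Re\int\langle\mu f_z,\nabla_{\bar z}W\rangle+4\int|\mu f_z|^2,$$
where
\begin{equation}\label{index}
\begin{split}
I(W)&=\int\big(|\nabla_zW|^2+|\nabla_{\bar z}W|^2+|W\wedge f_z|^2+|W\wedge f_{\bar z}|^2\big)\\
&=2\int\big(|\nabla_{\bar z}W|^2+|W\wedge f_z|^2\big).
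\end{split}
\end{equation}
The second equality is integration by parts. Since harmonic maps minimize energy, $\Levi_E(\mu)$ is the minimum of this coefficient over $W$.

For (ii), let $w$ be the harmonic diffeomorphism from $X$ to a hyperbolic surface with Hopf differential $\Phi$ \cite{Wolf}. Let $H$ and $L$ be its holomorphic and antiholomorphic energy densities. The energy density of $f$ is at most $H+L$ by \cite[Lemma 2.1]{DT}. We have $H\ge1$ and $\int(H-L)=\Area(X)$. Therefore $\int(H-1)=\int L\le\int\sqrt{HL}=\|\Phi\|$, and (ii) follows.
\end{proof}

Now let $Z$ be a closed or finitely punctured Riemann surface, and let $f\colon\tilde Z\to\h^3$ be a nonconstant equivariant conformal harmonic map. Then $f_z$ spans a holomorphic line bundle $\mathcal L\subset f^*T\h^3\otimes\C$ over $Z$. It has negative curvature away from the branch points, by the Gauss equation. Call a smooth compactly supported Beltrami differential $\mu$ \emph{null} if $\nabla_{\bar z}W=\mu f_z$ for some section $W$ of $\mathcal L$ with $\nabla W\in L^2$.

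\begin{lemma}\label{null}
If $Z$ has positive genus, then not every $\mu$ is null. If $Z$ is closed, then the codimension of the null differentials is at least the genus of $Z$.
\end{lemma}

\begin{proof}
In the closed case the codimension is $\dim H^1(Z,\mathcal L)$. Since $\deg\mathcal L<0$, the Riemann--Roch theorem gives the bound.

Suppose that $Z$ is punctured and every $\mu$ is null. Let $x$ be an unbranched point. Cut off the local vector field $z^{-1}\partial_z$ at $x$, and let $\mu$ be its $\bar\partial$-derivative away from $x$. We obtain a meromorphic section $s_x$ of $\mathcal L$ whose only pole is a simple one at $x$. Near a puncture, $|s_x|$ is subharmonic with finite Dirichlet integral. Its circle means are convex in $\log r$ and are $O(\sqrt{|\log r|})$, so $|s_x|$ is bounded there.

Thus $\log|s_x|$ is subharmonic on $\overline Z\sm x$, with total Riesz mass $2\pi$. The curvature of $\mathcal L$ contributes a positive part of this mass, so every atom is less than $2\pi$. Hence $s_x$ has no zeros, and $|s_x|^{-1}$ is square integrable near the punctures. For $y\ne x$, the function $s_x/s_y$ therefore extends meromorphically to $\overline Z$ with a single simple pole. So $Z$ has genus zero.
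\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
\emph{Step 1: a mountain pass.}
Let $\mu_1,\mu_2$ be Beltrami differentials of norm at most one. On the family $X_{s\mu_1+t\mu_2}$, near $(0,0)$, the logarithm of the length of a loop has derivatives of each positive order bounded independently of $X$ and of the loop. Indeed, complex length is a holomorphic function on quasifuchsian space with positive real part, so its logarithm has bounded imaginary part.

Choose a smooth function $\chi\le0$ on $(0,\infty)$ that equals $\log$ near $0$ and vanishes above the Margulis constant. Choose loops $\gamma_i$ filling $S$. Put
$$\psi(X)=\sum_c\chi(\ell_X(c)),\qquad b(X)=\log\Big(1+\sum_i\ell_X(\gamma_i)\Big),$$
where the first sum is over all loops. Both functions have bounded differential and bounded Levi form, and $b$ is proper. For small $\ep>0$ let
$$F_\ep=E+\ep\psi-\ep^2b-r_\ep.$$
Here $r_\ep\ge0$ is chosen to make $F_\ep$ a Morse function, and $r_\ep$, $dr_\ep$ and $\Levi_{r_\ep}$ are bounded by $\ep^2$.

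The function $F_\ep$ satisfies the Palais--Smale condition for the complete Teichm\"uller metric. Indeed, a bound on $dF_\ep$ bounds $\|\Phi\|$ and hence $E$, by Lemma \ref{variation}. A lower bound on $F_\ep$ then bounds $b$.

Suppose that two points lie in different components of $\{E>R\}$. For small $\ep$ they lie in different components of $\{F_\ep>R\}$, since $F_\ep\le E$. On a fixed path between them we have $F_\ep>c_0$, with $c_0>0$ independent of $\ep$. By Morse theory, $F_\ep$ has a critical point $X_\ep$ with $F_\ep(X_\ep)\ge c_0$ at which the Hessian has exactly one positive eigenvalue. The Hessian is then nonpositive on a complex hyperplane. So
\begin{equation}\label{noplane}
\Levi_{F_\ep}\text{ is not positive definite on any complex plane in }T_{X_\ep}\TT.
\end{equation}

\emph{Step 2: the limit.}
Let $\ep\to0$ along a sequence. After changes of marking, we may assume that $X_\ep$ converges to a stable curve obtained by pinching loops $c_1,\dots,c_k$, where $k\ge0$. We have $\|\Phi\|=O(\ep)$. By Lemma \ref{variation}(ii), the energies are bounded and no energy is lost in the necks. After conjugation, a subsequence of the harmonic maps converges smoothly on each component to an equivariant conformal harmonic map. Since $E(X_\ep)\ge c_0$, the limit $f$ is nonconstant on some component $Z$.

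Let $M$ be a finite-dimensional space of smooth compactly supported Beltrami differentials on $Z$ containing no nonzero null element. Transplant $M$ to $X_\ep$. We claim that $\Levi_E$ is uniformly positive on $M$ for small $\ep$. Otherwise $\Levi_E(\mu_\ep)\to0$ along a subsequence, with $\mu_\ep\to\mu\ne0$ in $M$. The sections $W_\ep$ of Lemma \ref{variation}(iii) have bounded $I(W_\ep)$. Where $f$ is an immersion, the last two terms in the first line of \eqref{index} control $|W_\ep|^2$. So $W_\ep$ is locally bounded in $H^1$, and a weak limit shows that $\mu$ is null. This proves the claim.

For each node $c_i$, choose a middle subcylinder of its collar whose area tends to zero and whose modulus is asymptotic to $\pi/\ell_{X_\ep}(c_i)$. Let $w$ be a flat coordinate on it with real period. Let $\nu_i$ be $d\bar w/dw$ on this cylinder and zero elsewhere. Then $\Levi_E(\nu_i)\to0$ by Lemma \ref{variation}(ii) and (iii).

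The deformation by $\mu+\sum t_i\nu_i$, with $\mu\in M$, multiplies the modulus of the $i$th cylinder by $(1-|t_i|^2)/|1+t_i|^2$. So the change in $\log\ell(c_i)$ tends to $\log\big(|1+t_i|^2/(1-|t_i|^2)\big)$. The other terms of $\psi$ tend to functions of $\mu$ alone, because the $t_i$ do not affect the limiting stable curve. By Step 1, these convergences are smooth. Hence
$$\Levi_\psi\Big(\mu+\sum t_i\nu_i\Big)\ge\tfrac12\sum|t_i|^2-K\|\mu\|^2$$
for a constant $K$ and all small $\ep$.

\emph{Step 3: a positive plane.}
If $k=0$, we can take $\dim M=2$ by Lemma \ref{null}, and $\Levi_{F_\ep}$ is positive on $M$. If $k\ge2$, it is positive on the span of $\nu_1$ and $\nu_2$, because $\Levi_E\ge0$.

If $k=1$, then $Z$ has positive genus, and we can take $M=\C\mu$ with $\|\mu\|=1$. Consider the vector $s\mu+t\nu_1$. Where $|t|^2\ge4K|s|^2$, the term $\ep\psi$ makes $\Levi_{F_\ep}$ positive. Elsewhere $\Levi_E$ is uniformly positive, since $\Levi_E(\nu_1)\to0$. Each case contradicts \eqref{noplane}.
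\end{proof}

\section{Realizable extensions of laminations}\label{s:ext}

\begin{lemma}\label{labels}
Let $\nu$ be a realizable lamination whose complement $W$ is connected and bounded by crowns. Then the spikes of a lift $\tilde W$ carry at least three labels. If $\nu$ is oriented, then the positive spikes of $\tilde W$ carry at least two labels, and so do the negative ones.
\end{lemma}

\begin{proof}
Suppose that the positive spikes have a single label. The forward label is then a locally H\"older function on $\tilde\nu$ that is constant on the boundary of each complementary region. Extend it by constants to a continuous equivariant map $\tilde S\to\rs$. A transversal meets $\nu$ in a set of Hausdorff dimension zero \cite{BS}. So the image has dimension zero, and it is connected. It is therefore a point fixed by $\rho$, a contradiction.

If $\tilde W$ has only two labels, apply the same argument to the unordered pair of labels of a leaf.
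\end{proof}

A \emph{labeled polygon} is one whose adjacent vertices have distinct labels. A vertex is \emph{folded} if its two neighbors have the same label. A triangulation is \emph{good} if all its edges are good. For exactly four labels, the second part of the next lemma is due to Gravier and Payan \cite{GP}.

\begin{lemma}\label{polygon}
A labeled polygon with at least three labels has a good triangulation. If it has at least four labels, then any two good triangulations are connected by flips through good triangulations.
\end{lemma}

\begin{proof}
If some label occurs only at one vertex $v$, then the cone from $v$ is good. Every good triangulation reaches this cone by flipping edges opposite $v$.

Otherwise choose an unfolded vertex $v$. Cutting off the ear at $v$ loses no label, so existence follows by induction. For the second part it suffices, again by induction, to flip a good triangulation until it contains this ear.

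The vertices $w_1,\dots,w_m$ joined to $v$ form a labeled polygon. If they carry three or more labels, take a good triangulation of this polygon and remove its ears one at a time, keeping $w_1$ and $w_m$. Each removal is a flip of an edge $vw_i$.

Suppose that they carry only two labels. Among the vertices whose label differs from those of $v$ and all $w_i$, choose a vertex $z$ separated from $v$ by the fewest edges. Flip these edges in turn, starting from $z$. Every new edge ends at $z$ and is good. At the end $z$ is joined to $v$, and the previous case applies.
\end{proof}

\begin{proposition}\label{extend}
Let $\nu$ be a connected, oriented, chain recurrent and realizable lamination whose complement $W$ is connected and bounded by crowns. Then adding finitely many arcs extends $\nu$ to a member of $\RR_\rho$.
\end{proposition}

\begin{proof}
If $W$ is not a disk, then it contains a good nonseparating arc between spikes of opposite signs. For an annulus this holds because otherwise $\tilde W$ would have only two labels. If $W$ has positive genus or at least three crowns, then there is a quadrilateral bounded by one boundary leaf and three nonseparating arcs with ends of opposite signs. These three arcs cannot all be bad.

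By (C1), we may therefore assume that $W$ is a polygon with $4g-2$ vertices of alternating signs. We need a good triangulation with a diagonal between positive vertices and a diagonal between negative vertices.

By Lemma \ref{labels}, there are at least two unfolded vertices of each sign. Choose nonadjacent unfolded vertices $u$ and $w$ of opposite signs, and cut off the ears at both. If at least three labels remain, we are done by Lemma \ref{polygon}. Otherwise the remaining vertices alternate between two labels, and neither label occurs at $u$ or $w$. Let $u,z_1,\dots,z_m,w$ be the longer boundary path from $u$ to $w$, and let $y$ be the other neighbor of $u$.

If $g\ge3$, then $m\ge4$. Cut along the good diagonal $yz_3$, and cone the two pieces from $u$ and from $w$. The diagonals $yz_3$ and $uz_2$ have the required signs.

If $g=2$, then $W$ is a hexagon, and $\iota$ rotates it by $\pi$. If $u$ and $w$ had the same label, then all opposite vertices would have equal labels. The half-turn of \S\ref{s:two} would then fix three points. So $uw$ is good, and we use $uw$, $uz_2$ and $wy$.
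\end{proof}

\section{Laminations spiraling onto a loxodromic loop}\label{s:spiral}

Fix a coloring of $\RR_\rho$. Let $a$ be an oriented nonseparating loxodromic loop. Choose a \emph{sign}, that is, one of the twists $D=D_a^{\pm1}$. Regard $Y=S\sm a$ as a surface with two punctures. Straighten each arc of $Y$ to a leaf that spirals onto $a$ as the images of transversals under $D^k$ do when $k\to\infty$. At one puncture, $P$, these leaves are asymptotic to $a$ in the forward direction. At the other, $Q$, they are asymptotic to it in the backward direction. Thus the lifts of $P$ are labeled by attracting fixed points, and the lifts of $Q$ by repelling ones. We speak of $PP$-arcs, $PQ$-arcs and $QQ$-arcs.

A \emph{chamber} is a good triangulation $T$ of $Y$ containing a $PP$-arc and a $QQ$-arc. Equivalently, $T$ is good and admits positive weights with equal totals at $P$ and $Q$. Equivalently again, $a\cup T\in\RR_\rho$. So each chamber has a color.

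By Proposition \ref{extend}, any nonempty collection of independent good $PQ$-arcs lies in a chamber. If there is no good $PQ$-arc, then all labels on $\tilde Y$ equal one point, which $\rho(\pi_1Y)$ fixes. By Lemma \ref{pair}, at least one of the two signs has chambers.

\begin{proposition}\label{unique}
All chambers of a given sign have the same color.
\end{proposition}

The rest of \S\ref{s:spiral} proves this. We assume that chambers exist.

\subsection{Perturbing the closed leaf}\label{s:perturb}
Let $\sigma$ be a collection of independent good arcs with positive weights, whose total is $\Theta$ at each puncture. We call the spikes of $Y\sm\sigma$ its \emph{corners}. Take a flat cylinder of circumference $\Theta$ with core $a$. Divide its boundary into intervals according to the weights, and glue them as $\sigma$ prescribes, after a twist by $t\in\R$.

For almost all weights and twists, the vertical foliation has no saddle connection. It then defines a minimal lamination $\mu$ on $S$ whose complement is identified with $Y\sm\sigma$. This lamination is nonorientable if $\sigma$ has a $PP$-arc. The laminations $\mu_k=D^k\mu$ converge to $a\cup\sigma$. For a chamber $T\supset\sigma$, the arcs of $T\sm\sigma$ extend $\mu_k$ to complete laminations converging to $a\cup T$. For large $k$, these are realizable and have the color of $T$.

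We compute how the labels move. Fix a lift of $a$, and a coordinate $\zeta$ on $\rs$ in which its holonomy is $\zeta\mapsto m\zeta$ with $|m|<1$. On the $Q$ side of this lift, the lifted arcs of $\sigma$ occupy consecutive intervals of $\R$. Let $\eta(s)$ be the label of the far end of the arc at position $s$. This is a step function with values in $\C$, because the arcs are good. It satisfies $\eta(s+\Theta)=m\eta(s)$, and it jumps exactly at the unfolded corners at $Q$.

The spike of $\mu_k$ at position $s$ on the $P$ side crosses $a$ and enters the arc at position $s+t+k\Theta$. Translate it back by $a^{-k}$ and apply (R1). We find that its label is
\begin{equation}\label{asymp}
\zeta=m^k\big(\eta(s+t)+o(1)\big)\qquad(k\to\infty).
\end{equation}

\begin{lemma}\label{separate}
Suppose that some corner at $Q$ is unfolded. Suppose also that either it is the only such corner, or $\sigma$ contains a $PQ$-arc. Given lifts of two distinct corners at $P$, we can choose $\mu$ so that their labels for $\mu_k$ differ for all large $k$. The same holds with $P$ and $Q$ exchanged.
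\end{lemma}

\begin{proof}
We may assume that both labels for $a\cup\sigma$ are $\zeta=0$. The second corner belongs to a translate of our lift of $a$, by an element whose holonomy fixes $0$ with some derivative $c\ne0$. By \eqref{asymp}, the two labels are $m^k(\eta(s+t)+o(1))$ and $m^k(c\,\eta(s'+t)+o(1))$, where $s'\not\equiv s$ modulo $\Theta$.

If the leading terms agree for almost every $t$, then the set of jumps of $\eta$ is invariant under translation by $s'-s$. This is impossible if there is one jump modulo $\Theta$. In general it forces $(s'-s)/\Theta$ to be rational. If there is a $PQ$-arc, then this ratio varies with its weight, and so it is irrational for almost all weights.
\end{proof}

\subsection{Genus two}
Let $g=2$. Then $Y/\iota$ is a plane with four cone points, and the $PQ$-arcs are the preimages of the rays from cone points to infinity. A \emph{basis} is a set of four disjoint rays, one from each cone point. It cuts $Y$ into two quadrilaterals. A chamber consists of a basis of good rays, the $PP$-diagonal of one quadrilateral, and the $QQ$-diagonal of the other.

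Fix a lift of $P$, with holonomy $A$ and label $p$, and let $p'$ be the other fixed point of $A$. A lifted $PQ$-arc starting there is reversed by a lift of $\iota$. If $r$ is the corresponding half-turn, then the far end of the arc has label $r(p)$. We say that the ray has \emph{type} $0$ if $r(p)=p$, type $1$ if $r(p)=p'$, and type $2$ otherwise.

For four consecutive lifts from a basis we have $r_1r_2r_3r_4=A^{\pm1}$. A \emph{Hurwitz move} replaces one of two adjacent half-turns by its conjugate by the other. These moves connect all bases, and also all bases containing a given ray. Any three of the $r_i$, together with $A$, generate the holonomy of $Y/\iota$. The existence of chambers and Lemma \ref{pair} therefore give:
\begin{itemize}
\item[($*$)] no three of the $r_i$ fix $p$, and no three preserve $\{p,p'\}$.
\end{itemize}
In particular, every chamber contains a ray of type $2$.

\begin{lemma}\label{typetwo}
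All chambers containing a given ray $e$ of type $2$ have the same color.
\end{lemma}

\begin{proof}
Join two such chambers by a sequence of triangulations, not necessarily good, each containing $e$, a $PP$-arc and a $QQ$-arc. This can be done by Hurwitz moves, which flip one $PQ$-arc, and by simultaneous flips of the two diagonals.

Apply \S\ref{s:perturb} to $\sigma=\{e\}$, and let $p_k$ be the label of the positive spike of $\mu_k$. Since $e$ has type $2$, the function $\eta$ does not vanish. So $p_k\to p$ and $p_k\ne p$, by \eqref{asymp}.

Each arc in our sequence is good for $\mu_k$ unless $p_k$ is fixed by a certain element of $\PSL$ that does not depend on $k$. For a $PQ$-arc this element is a half-turn. For the other arcs it is the holonomy of a nonseparating loop in the one-holed torus $Y\sm e$. If that holonomy were trivial, then so would be the holonomy of the boundary. Then $A$ would commute with the holonomy of a loop closing up $e$, and $e$ would have type $1$.

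So all these elements are nontrivial, and for large $k$ the sequence gives flips within $\RR_\rho$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unique} for $g=2$]
By Lemma \ref{typetwo}, each ray of type $2$ has a color. Two such rays in a common basis are independent, so they lie in a common chamber and have the same color.

Let $u,v$ be two rays of a basis, both of type $0$ or both of type $1$. We claim that the rays of type $2$ lying in a basis with $u$ and $v$ have a single color.

The rays $u$ and $v$ divide a neighborhood of infinity into two sectors. The rays from the other two cone points to one sector form a sequence $(w_j)_{j\in\mathbb Z}$ in which consecutive terms complete the basis. The product $B=r_{w_j}r_{w_{j+1}}=r_uA^{\pm1}r_v$ does not depend on $j$. If $u,v$ have type $0$, then $B$ is loxodromic and fixes $p$, so each $r_{w_j}$ takes $p$ to the other fixed point of $B$. If $u,v$ have type $1$, then $B$ fixes $p$ and $p'$. Since $r_{w_j}$ inverts $B$, property ($*$) forces $B=1$. In both cases all the $w_j$ have the same type. Some ray to one sector lies in a basis with some ray to the other, and the claim follows.

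By ($*$), a basis with no ray of type $2$ has two rays of each of the types $0$ and $1$, and its half-turns of type $0$ do not fix $p'$. So any Hurwitz move on adjacent rays of different types produces a ray of type $2$. Split the basis into two such adjacent pairs. Replace the ray of type $0$ in one pair, and the ray of type $1$ in the other. The two new rays lie in a common basis. Hence the colors that the claim attaches to the pair of type $0$ and to the pair of type $1$ are both defined, and they agree. Give this color to the original basis. Give every other basis the color of its rays of type $2$.

Two bases that differ by a Hurwitz move share three rays. Either one of the three has type $2$, or two of them have equal type. In both cases the two bases have the same color.
\end{proof}

\subsection{Graphs of good arcs}
Let $W$ be a component of the complement in $Y$ of some disjoint good arcs. Two nonseparating arcs of $W$ are \emph{adjacent} if they are independent.

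\begin{lemma}\label{crowngraph}
Choose some crowns of $W$, and consider only arcs ending in their spikes.
\begin{itemize}
\item[(i)] If there is a nonseparating arc, then there is a good one.
\item[(ii)] If there are two independent arcs, then the graph of good nonseparating arcs is connected.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha$ be bad and nonseparating. Cut $W$ along $\alpha$, and take a spike $v$ between $\alpha$ and a boundary edge of $W$. The arc $\alpha'$ cutting off the ear at $v$ is good and nonseparating. We call it a \emph{repair} of $\alpha$. This proves (i).

For (ii), note first that the graph of all nonseparating arcs is connected. Indeed, in one triangulation any two such arcs are adjacent or have a common neighbor. A flip retains at least one of them, and flips connect all triangulations \cite{Hatcher}.

Let $\alpha$ be bad. It has a good neighbor, since $W\sm\alpha$ contains a triangle with one side on a chosen crown and two nonseparating sides. We claim that every good neighbor $\beta$ is connected through good arcs to every repair $\alpha'$.

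If $\beta$ has an end at $v$, slide its end nearest $\alpha$ along $\alpha$. As $\alpha$ is bad, the result is good, and it is adjacent to both $\beta$ and $\alpha$. After at most two slides the arc avoids $v$, and it is then adjacent to $\alpha'$. This proves the claim.

So each bad arc determines one component of the good graph, containing all its repairs and good neighbors. If two bad arcs are adjacent, then one has a repair adjacent to the other, and they determine the same component. This proves (ii).
\end{proof}

\begin{lemma}\label{loopgraph}
Suppose that $W$ has positive genus and has $P$ as a puncture. Suppose also that the lifts of $P$ in $\tilde W$ carry more than one label. Then the graph of good nonseparating $PP$-arcs of $W$ is nonempty and connected. The same holds for $Q$.
\end{lemma}

\begin{proof}
Good $PP$-arcs exist, since the lifts of simple arcs connect all lifts of $P$. Let $z$ and $z'$ be two of them, possibly separating. Surgery of $z$ along an initial segment of $z'$ gives two arcs that meet $z'$ fewer times and bound a triangle with $z$. One of them is good. So $z$ and $z'$ are joined by a sequence of good arcs in which consecutive terms are disjoint.

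Let $N(z)$ be the set of good $PP$-arcs that are nonseparating in a component of $W\sm z$. By Lemma \ref{crowngraph}, it is nonempty and lies in one component of our graph. This component contains $z$ if $z$ is nonseparating.

Let $z$ and $z'$ be disjoint. If they cross at $P$, they are adjacent. Otherwise cutting along both creates three crowns, and some piece has positive genus or has two of these crowns. Then $N(z)\cap N(z')\ne\emptyset$ by Lemma \ref{crowngraph}(i).
\end{proof}

\subsection{Genus at least three}
Let $g\ge3$.

\begin{lemma}\label{system}
Let $\sigma$ be a collection of independent good arcs containing a $PP$-arc and a $QQ$-arc. Then $\sigma$ lies in a chamber, and all chambers containing $\sigma$ have the same color.
\end{lemma}

\begin{proof}
Existence follows from Lemmas \ref{crowngraph}(i), \ref{labels} and \ref{polygon}. For uniqueness we use downward induction on the number of arcs. Let $W=Y\sm\sigma$.

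\emph{Case 1: $W$ is a disk.} With four or more labels, apply Lemma \ref{polygon}. Otherwise there are exactly three labels. Some corner is unfolded, say at $Q$, and $\sigma$ contains a $PQ$-arc. Since $W$ is a disk, there are ends of other arcs at $P$ on both sides of a $PP$-arc. So there are at least four corners at $P$, and two of them have the same label. By Lemma \ref{separate}, we can arrange that the polygon complementary to $\mu_k$ has at least four labels. Lemma \ref{polygon} and (C2) then connect any two given chambers by flips at $\mu_k$.

\emph{Case 2: $W$ is an annulus.} It has $4g-4\ge8$ corners. By Case 1, each good arc between its two crowns has a color. We must show that these colors agree.

Let $x_i$ and $y_j$ be the consecutive vertices on the two sides of $\tilde W$, where the crown of the $y_j$ has at least two spikes. Of the arcs $x_iy_j$ and $x_iy_{j+1}$, at least one is good. Moreover $x_iy_j$ is disjoint in $W$ from each of $x_iy_{j+1}$, $x_iy_{j+2}$, $x_{i+1}y_j$ and $x_{i+1}y_{j+1}$. So if two colors occur, they occur on disjoint arcs $e$ and $e'$.

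These arcs cut $W$ into two polygons, and they lie in no common chamber. So one polygon, $\Pi$, has only two labels. The other, $\Pi'$, has at least three by Lemma \ref{labels}. We claim that $\Pi'$ does not have edges on both crowns. If it did, a good triangulation of $\Pi'$ would contain a diagonal $e''$ between the crowns. Both polygons cut out by $e$ and $e''$ would contain a good triangle, so $e$ and $e''$ would lie in a common chamber. So would $e'$ and $e''$, a contradiction.

Thus $\Pi'$ has a single vertex $x$ on one crown. Write $e=xt$ and $e'=xt'$, and choose the pair so that $\Pi'$ has the fewest vertices. Then no diagonal $e''$ of $\Pi'$ from $x$ is good. Otherwise $e''$ differs in color from one of $e$ and $e'$. For that new pair, the polygon with at least three labels is either smaller than $\Pi'$ or has edges on both crowns, and both are impossible.

So every vertex of $\Pi'$ strictly between $t$ and $t'$ has the label of $x$. Both $\Pi$ and $\Pi'$ have an even number of vertices, so there is exactly one such vertex $y$. The labels of $t$, $x$ and $t'$ are distinct. It follows that $x$ and $y$ are the only unfolded corners of $W$, and that every corner other than $y$ occurs in $\Pi$.

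If $x$ and $y$ are at different punctures, then Lemma \ref{separate} applies at both punctures. Among the seven or more corners in $\Pi$, two have the same puncture and the same label. If $x$ and $y$ are both at $Q$, say, then $\sigma$ contains a $PQ$-arc. There are then at least three corners at $P$, all in $\Pi$, and two have the same label.

In either case, Lemma \ref{separate} lets us arrange that $\Pi$ has at least three labels for $\mu_k$. Then $\mu_k$ has a realizable complete extension containing both $e$ and $e'$. Also each of $W\sm e$ and $W\sm e'$ has at least four labels for $\mu_k$. By Lemma \ref{polygon}, $e$ and $e'$ have the same color, a contradiction.

\emph{Case 3: $W$ is neither a disk nor an annulus.} Every chamber containing $\sigma$ contains a nonseparating arc of $W$. By induction, each good nonseparating arc has a color, and adjacent arcs have the same color. Apply Lemma \ref{crowngraph}(ii).
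\end{proof}

\begin{proof}[Proof of Proposition \ref{unique} for $g\ge3$]
Call a good $PP$-arc and a good $QQ$-arc \emph{partners} if they are independent.

\emph{Step 1: every chamber contains partners.} Fill in the punctures of $Y$. The triangles with vertices at both $P$ and $Q$ form $n$ annuli. These separate a neighborhood of the $PP$-arcs, of some genus $h_P$, from a neighborhood of the $QQ$-arcs, of some genus $h_Q$. The two neighborhoods span nonzero subspaces of homology, of dimensions $2h_P+n-1$ and $2h_Q+n-1$. The dimensions add up to $2(g-1)\ge4$. So some $PP$-arc and some $QQ$-arc are homologically independent.

Let $y$ be a good nonseparating $QQ$-arc. By Lemma \ref{loopgraph}, it has a partner if and only if the lifts of $P$ in a lift of $Y\sm y$ carry more than one label. In that case Lemmas \ref{loopgraph} and \ref{system} show that the color of $\{x,y\}$ does not depend on the partner $x$. We call it the color of $y$. The same holds for $PP$-arcs, so two $QQ$-arcs with a common partner have the same color. It remains to compare two arbitrary $QQ$-arcs $y$ and $y'$ that have partners.

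\emph{Step 2: we may assume that $y$ and $y'$ are independent.} Of two independent good $QQ$-arcs, at least one has a partner. Otherwise all lifts of $P$ in $\tilde Y$ would have one label. Join $y$ to $y'$ by a path given by Lemma \ref{loopgraph}. If a vertex $z$ of this path has no partner, replace it by a path of its good neighbors, using Lemma \ref{crowngraph}(ii) in $Y\sm z$. All of these have partners.

\emph{Step 3: we may assume that $y$ and $y'$ cross at $Q$.} Otherwise $Y\sm(y\cup y')$ has a crown consisting of $y$ alone and a crown consisting of $y'$ alone. Take a good arc $z$ between these crowns. Slide one end along $y$ to get $z'$. Then slide the other end along $y'$, on the same side, to get $z''$. One of $z'$ and $z''$ is good, and it is independent of $z$. So one of the three arcs is good and has a partner, and each of them crosses both $y$ and $y'$ at $Q$.

\emph{Step 4.} Now $W=Y\sm(y\cup y')$ has positive genus, the puncture $P$, and one crown with four spikes. If the lifts of $P$ in $\tilde W$ carry more than one label, then $y$ and $y'$ have a common partner by Lemma \ref{loopgraph}. So assume that they carry a single label. Since $y$ and $y'$ have partners, this label changes across each lift of $y$ and across each lift of $y'$. Hence every $PP$-arc meeting $y\cup y'$ exactly once is good.

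Some nonseparating arc $z$ of $W$ between opposite spikes is good. Indeed, for each pair of opposite spikes, there is a spine of $W$ made of such arcs. If they were all bad, then the lifts of $Q$ would carry just two labels in $\tilde W$, and hence in $\tilde Y$. This would contradict Lemma \ref{pair}.

The arcs $y$, $y'$ and $z$ are independent and cross pairwise at $Q$. Take a $PP$-arc that meets $y'$ once and misses $y\cup z$. It is good and nonseparating. It is independent of each of $y$ and $z$, because these two cross. So it is a common partner of $y$ and $z$. Likewise $y'$ and $z$ have a common partner.
\end{proof}

\section{Colors of loxodromic loops}\label{s:colors}

\subsection{Disjoint loops}

\begin{proposition}\label{twoloops}
Let $a$ and $c$ be independent loxodromic loops. Then all chambers of $a$ and of $c$, of either sign, have the same color.
\end{proposition}

\begin{proof}
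Choose signs $D=D_a^{\pm1}$ and $D'=D_c^{\pm1}$. The surface $S\sm(a\cup c)$ has labeled punctures $P,Q$ at $a$ and $P',Q'$ at $c$. Call the two signs \emph{linked} if two disjoint good arcs match $\{P,Q\}$ with $\{P',Q'\}$.

Suppose that they are linked. The two arcs and the two loops form a lamination to which Proposition \ref{extend} applies. Let $\lam\in\RR_\rho$ be the resulting extension, and let $\mu$ be a minimal maximal measured lamination near $\lam$. Then $D^kD'^{\,l}\mu\to\lam$ as $k,l\to\infty$. For large fixed $l$, the limit as $k\to\infty$ is a chamber of $a$ near $\lam$. The same holds for $c$. So linked signs both have chambers, and these have the same color by Proposition \ref{unique}.

Suppose that some pair of signs is not linked. We claim that the holonomy $G$ of $S\sm(a\cup c)$ fixes a point $o$ which is the label of at least three punctures. This is clear if every arc from $a$ to $c$ is bad. Otherwise let $e$ be a good one, say from $Q$ to $P'$. All arcs from $P$ to $Q'$ that miss $e$ are bad. So in a lift of the complement of $e$, all lifts of $P$ and $Q'$ have a single label $o$, and the holonomy of this complement fixes $o$.

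If neither spike along $e$ had label $o$, then disjoint arcs $PP'$ and $QQ'$ in the complement of $e$ would link the signs. So one spike has label $o$, and the peripheral element there fixes $o$. Together with the holonomy of the complement of $e$, it generates $G$. This proves the claim.

By Lemma \ref{pair}, $o$ is the only fixed point of $G$. For each of the two loops there are two possibilities:
\begin{itemize}
\item[(a)] For each sign, exactly one of its punctures has label $o$. Then gluing along this loop gives a subsurface whose holonomy still fixes $o$.
\item[(b)] For one sign both of its punctures have label $o$, and for the other sign neither does.
\end{itemize}
By the claim, one of the loops, say $a$, satisfies (b). If $c$ satisfies (a), then the first sign of $a$ has no chambers, and the second is linked to both signs of $c$. If $c$ satisfies (b), then three of the four pairs of signs are linked. In both cases the proposition follows.
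\end{proof}

By Lemma \ref{unbounded}, every nonseparating loxodromic loop is independent of some loxodromic loop. So all its chambers have a single color, which we call the \emph{color of the loop}.

Two disjoint homologous loxodromic loops are both independent of a third loxodromic loop, again by Lemma \ref{unbounded}, so they have the same color. Each side of a separating loxodromic loop contains nonseparating loxodromic loops. All of these therefore have one color, and we give it to the separating loop. Comparing with nonseparating loops on the outer sides, we obtain:

\begin{corollary}\label{disjoint}
Disjoint loxodromic loops have the same color.
\end{corollary}

\subsection{Loops with large traces}

\begin{lemma}\label{farey}
There is a universal constant $R$ such that two loops $a,b$ meeting once have the same color whenever $|\tr\rho(a)|\ge R$ and $|\tr\rho(b)|\ge R$.
\end{lemma}

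\begin{proof}
Base $a$ and $b$ at their intersection point. If their axes come within distance one of each other, orient the loops so that the axes make an angle of at most $\pi/2$ there, after parallel transport. Otherwise orient them arbitrarily. For large $R$, the broken geodesics representing positive words in $a$ and $b$ are uniform quasigeodesics. In the one-holed torus around $a\cup b$, the loops given by positive words have the rational slopes of a closed interval $J$ from $a$ to $b$. All limits of these loops are realizable.

Let $s\in J$, and let $\nu$ be the limit of the loops whose slopes tend to $s$ from one side. If $s$ is irrational, then $\nu$ is minimal and does not depend on the side. If $s$ is rational, then $\nu$ is the loop of slope $s$ together with a $PQ$-arc. By Proposition \ref{extend}, $\nu$ extends to some $\lam\in\RR_\rho$.

For rational $s'$ near $s$ on the chosen side, a corresponding limit $\nu'$ is close to $\nu$. The arcs of $\lam\sm\nu$ extend $\nu'$ to a chamber close to $\lam$. So the loop of slope $s'$ has the color of $\lam$. If $s$ is rational, so does the loop of slope $s$. Thus the color extends to a locally constant function on $J$.
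\end{proof}

\begin{proposition}\label{large}
For any two nonseparating loops $a$ and $b$ there is a constant $R$, independent of $\rho$ and of the coloring, such that $a$ and $b$ have the same color whenever $|\tr\rho(a)|\ge R$ and $|\tr\rho(b)|\ge R$.
\end{proposition}

\begin{proof}
Otherwise take a sequence of counterexamples with $R\to\infty$. After passing to a subsequence, each loop is either \emph{small}, with bounded trace, or \emph{large}, with trace tending to infinity and with eventually constant color. Call a subgroup or subsurface \emph{bounded} if its characters are bounded. We use the criterion of \S\ref{s:traces} as one uses Serre's lemma for actions on trees.

\emph{Step 1: pairs.} The large nonseparating loops of an unbounded one-holed torus have one color. If its boundary is large, this follows from Corollary \ref{disjoint}. Otherwise the identity
$$\tr[x,y]=\tr^2x+\tr^2y+\tr^2xy-\tr x\tr y\tr xy-2$$
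shows that no two small loops are adjacent in the Farey graph. The large loops then span a connected subgraph, and Lemma \ref{farey} applies. The large boundary loops of an unbounded pair of pants also have one color.

Consider homologically independent based loops that are disjoint away from the base point. A neighborhood of two of them is a one-holed torus or a pair of pants. So each unbounded pair $\{x,y\}$ has a color.

\emph{Step 2: unbounded pairs $\{x,y\}$ and $\{x,z\}$ have the same color.} We may assume that $x$ is small.

Suppose that both $y$ and $z$ cross $x$. In the sequence $D_x^ky$ no two consecutive loops are small, and the same holds for $D_x^lz$. The loops $y$ and $z$ give disjoint arcs in $S\sm x$. So $D_x^ky$ and $D_x^lz$ meet at most $|k-l-k_0|$ times, for some $k_0$. We thus find large loops meeting at most once, and they have the same color.

If only $z$ crosses $x$, then each boundary loop of the pants $\{x,y\}$ meets each $D_x^lz$ at most once, and we conclude in the same way.

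If neither crosses $x$, then the boundary loops of the two pants meet at most once, unless a neighborhood of $x\cup y\cup z$ is a four-holed sphere. In that case the pants have boundaries $\{x,t,u\}$ and $\{x,t',u'\}$, where $x$, $t$ and $t'$ are distinct boundary components of the sphere. We are done if $t$ or $t'$ is large. So assume that both are small and that $u$ and $u'$ are large.

The complement of the sphere is connected. Hence there are disjoint loops $w$ and $w'$, each meeting the sphere in one arc, with $w$ running from $x$ to $t$ in the first pants and $w'$ from $x$ to $t'$ in the second. The group $\langle x,w,D_tw\rangle$ contains $u$, and $w$ differs from $D_tw$ by the small element $t$. So one of the tori $\{x,w\}$ and $\{x,D_tw\}$ is unbounded. It is disjoint from $u$, and so it has the color of $u$. The same holds for $w'$ and $u'$. The first case now compares the two tori.

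\emph{Step 3: generating systems.} Take $2g$ based loops cutting $S$ into a disk. Some pair of them is unbounded, and we claim that all unbounded pairs have one color. By Step 2, it suffices to exclude unbounded pairs $\{x_1,x_2\}$ and $\{x_3,x_4\}$ for which the four mixed pairs are bounded. Let $(g_{ij})$ be the Gram matrix of the traceless parts of the $\rho(x_i)$. Its determinant vanishes, since $\dim\mathfrak{sl}_2=3$. But only $g_{12}$ and $g_{34}$ tend to infinity, so the term $g_{12}^2g_{34}^2$ dominates the determinant. This proves the claim.

Any two such systems are related by slides, each of which replaces a loop $x$ by $xz$ for an adjacent loop $z$ \cite{Bene}. A slide clearly preserves the color if $\{x,z\}$ is unbounded, or if some pair avoiding $x$ is unbounded. Otherwise some $\{x,y\}$ is unbounded. Then $\langle xz,y,z\rangle$ is unbounded, and so $\{xz,y\}$ is unbounded. Step 2 shows that the color is preserved in this case too. Each of $a$ and $b$ belongs to a system, so they have the same color, a contradiction.
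\end{proof}

\subsection{Coloring the points of large energy}
Choose representatives of the finitely many topological types of pants decompositions, with Fenchel--Nielsen coordinates. For each, let $K_j\subset\TT$ be the open set where the cuff lengths and the absolute values of the twist angles are less than a large constant. The mapping class group translates of $K=\bigcup K_j$ cover $\TT$, and only finitely many of them meet $K$ \cite[\S6.6]{Buser}. Let $\Sigma$ be a finite generating set of the mapping class group that contains every $\sigma$ with $\sigma K\cap K\ne\emptyset$.

A mapping class $\phi$ is \emph{adapted} to $X$ if $X\in\phi K_j$ for some $j$. This provides $X$ with cuffs. Fix $\ep_0>0$ so small that every loop with $\ell_X(c)\le\ep_0$ is one of them.

Let $\mathcal F$ be a finite set of nonseparating loops that contains test loops for $S$, and for each component of the complement of each standard cuff. Put
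$$N(\phi)=\max_{\gamma\in\phi\mathcal F}|\tr\rho(\gamma)|.$$
Let $R_0>2$ be a constant that works in Proposition \ref{large} for all pairs in $\bigcup_{\sigma\in\Sigma}\sigma\mathcal F$. If $N(\phi)\ge R_0$, give $\phi$ the common color of the loops in $\phi\mathcal F$ with $|\tr|\ge R_0$. For $\sigma\in\Sigma$, the colors of $\phi$ and $\phi\sigma$ agree whenever both are defined.

Call a loop $c$ \emph{stretched} on $X$ if $\ell_X(c)<\min\{\ep_0,\ell_\rho(c)\}$.

\begin{lemma}\label{bound}
For every $R$ there is an $R'$ with the following property. Let $X$ have no stretched loop, and let $\phi$ be adapted to $X$. Then $E(X)\le R'$ in each of the following cases:
\begin{itemize}
\item[(i)] $N(\phi)\le R$;
\item[(ii)] some cuff $c$ has $\ell_X(c)\le\ell_\rho(c)$, and there are integers $k_1\le0\le k_2$ with $N(D_c^{k_1}\phi)\le R$ and $N(D_c^{k_2}\phi)\le R$.
\end{itemize}
\end{lemma}

\begin{proof}
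All constants depend only on $R$ and the choices above. We construct a uniformly Lipschitz section of the flat $\h^3$-bundle over $X$. Up to a uniformly bilipschitz map, $X$ is obtained from a fixed hyperbolic surface, marked by $\phi$, by inserting a collar at each short cuff $c$. The collar has half-width $\log(1/\ell_X(c))+O(1)$, and its circumference at depth $s$ is comparable to $e^{-s}$. In both cases $\ell_\rho(c)=O(\ell_X(c))$ for every cuff.

In case (i), there is a uniformly Lipschitz section over the fixed surface. We may assume that along each cuff it is an orbit of a one-parameter group through $\rho(c)$, with rotation angle at most $\pi$. Move this orbit at unit speed toward the axis or the parabolic fixed point, stopping if it reaches the axis. After time $s$ its length is $O(\ell_\rho(c)+e^{-s})$. Use this homotopy on both halves of the collar.

In case (ii), we obtain two uniformly Lipschitz sections over the fixed surface cut along $c$. Their two boundary values differ by $\rho(c)^{k_1}$ and by $\rho(c)^{k_2}$, respectively. The geodesic interpolations between these sections are also uniformly Lipschitz. Since $k_1\le0\le k_2$, for one of them the two boundary values at a chosen point of $c$ have the same projection to the axis of $\rho(c)$.

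Both boundary curves have bounded length. So they lie within
$$\log(1/\ell_\rho(c))+O(1)\le\log(1/\ell_X(c))+O(1)$$
of the axis. We can therefore move both to the axis at bounded speed, so that they meet in the middle of the collar. The other collars are treated as before.
\end{proof}

\begin{lemma}\label{transition}
There is a constant $R_1$ such that the following holds. Let $X$ have no stretched loop, let $E(X)>R_1$, and let $\phi$ be adapted to $X$. Then $N(\phi)\ge R_0$, and every cuff $c$ with $\ell_X(c)\le\ell_\rho(c)$ has the color of $\phi$.
\end{lemma}

\begin{proof}
The first assertion is Lemma \ref{bound}(i). For the second, by Corollary \ref{disjoint} we may assume that every loop of $\phi\mathcal F$ disjoint from $c$ has $|\tr|<R_0$. Normalize $A=\rho(c)$ to be diagonal.

We claim that there is a constant $R\ge R_0$, depending only on the choices above, such that if $N(D_c^k\phi)$ stays bounded as $k\to+\infty$ or as $k\to-\infty$, then it is eventually at most $R$. We treat $k\to+\infty$, with $|A_{11}|>1$.

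Suppose that $c$ separates. Both sides have irreducible holonomy, since on each side the loxodromic element $A$ is a product of commutators. So there are elements $U$ and $V$ from the two sides with $U_{21}V_{12}\ne0$. Then $\tr(UA^kVA^{-k})$ is unbounded, and the hypothesis of the claim does not occur.

Suppose that $c$ does not separate, and let $B$ be the stable letter. Boundedness of $\tr(A^kBU)$ for all $U\in\rho(\pi_1(S\sm c))$ forces $B_{11}=0$, and it forces every $U$ to be upper triangular. After conjugation by diagonal matrices, $A^kB$ converges to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and each $U$ converges to its diagonal part. The limit is bounded in terms of $R_0$. This proves the claim.

Take $R_1$ from Lemma \ref{bound} for this $R$. Then, for one of the twists $D=D_c^{\pm1}$, we have $N(D^k\phi)>R$ for all $k\ge0$. So every $D^k\phi$ has the color of $\phi$. By the claim, the characters of $\rho\circ D^k$ tend to infinity along a subsequence.

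By Lemmas \ref{pair} and \ref{unbounded}, some nonseparating loop $\gamma$ disjoint from $c$ has $|\tr\rho(\gamma)|\ge R_0$. Choose a path $\phi=\phi_0,\dots,\phi_n$ in the Cayley graph of $\Sigma$ with $\gamma\in\phi_n\mathcal F$. For a suitable $k$ we have $N(D^k\phi_j)\ge R_0$ for all $j$. Then $D^k\phi$ has the color of $D^k\phi_n$. Since $D^k\gamma=\gamma$, this is the color of $\gamma$, and hence of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
Let $E(X)>R_1$. If $X$ has stretched loops, then they are disjoint and loxodromic, and we give $X$ their color. Otherwise we give $X$ the color of the mapping classes adapted to it.

This color is locally constant. That is clear near a point with a stretched loop. Near any other point $X$, an adapted mapping class remains adapted. A loop that becomes stretched arbitrarily near $X$ satisfies $\ell_X(c)=\min\{\ep_0,\ell_\rho(c)\}$, so it has the color of $X$ by Lemma \ref{transition}.

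By Theorem \ref{D}, the color is constant on $\{E>R_1\}$. If we pinch a loxodromic loop, it becomes stretched, and the energy in its collar tends to infinity. So all loxodromic loops have the same color.

Finally, any $\lam\in\RR_\rho$ is a limit of nonseparating loops. These are eventually loxodromic by (R1), and their chambers converge to $\lam$ because $\lam$ is maximal. So $\lam$ has this color too.
\end{proof}

\section{Characterization of $\PP_\rho$ via grafting}\label{s:main}

\subsection{Local results}
We use the following results of Baba. All of them hold for arbitrary holonomy.

A rectangle on a projective surface is \emph{supported} on a round cylinder in $\rs$ if it develops into the cylinder, with its vertical edges in the two boundary circles and its horizontal edges transversal to the circular foliation. If every branch of a traintrack is supported on a round cylinder, then every loop carried by the traintrack is isotopic to an admissible loop \cite[Lemma 7.2]{Baba15}.

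\begin{theorem}[{\cite[Theorem C and Propositions 7.3, 7.11, 7.12]{Baba15}}]\label{model}
Let $\beta$ be a $\rho$-equivariant pleated surface realizing a maximal lamination $\lam$. Let $\mathcal T$ be a sufficiently thin, nearly straight traintrack neighborhood of $\lam$. If $C\cong(\tau,L)\in\PP_\rho$ and $|L|$ lies in a sufficiently small neighborhood of $\lam$, then $\mathcal T$ embeds in $C$, respecting the marking, so that:
\begin{itemize}
\item[(i)] Each complementary trigon is developed by the normal projection of $\beta$ to $\rs$. It thus embeds in the ideal triangle, in a round disk, spanned by its three labels.
\item[(ii)] Each branch is supported on a round cylinder. The circle at a vertical edge bounds a plane that crosses the $\beta$-images of the leaves there nearly orthogonally. The horizontal edges are nearly orthogonal to the circular foliation.
\end{itemize}
\end{theorem}

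\begin{theorem}\label{baba}
Let $C\cong(\tau,L)\in\PP_\rho$.
\begin{itemize}
\item[(i)] \textup{\cite[Theorem B]{Baba15}} If $C'\cong(\tau',L')\in\PP_\rho$ and $L'$ crosses $L$ only at sufficiently small angles, then $\Gr_M(C)=\Gr_{M'}(C')$ for some admissible weighted multiloops $M$ and $M'$.
\item[(ii)] \textup{\cite[Theorem A]{Baba15}} If $L\ne\emptyset$, then there is a neighborhood $V$ of $[L]$ in $\PML$ such that every $C'\cong(\tau',L')\in\PP_\rho$ with $[L']\in V\sm\{[L]\}$ is a grafting of $C$ along a weighted multiloop.
\item[(iii)] \textup{\cite[Theorem 1.3]{Baba17}} If $c$ is admissible on $C$, then the bending laminations $L_n$ of $\Gr_c^n(C)$ converge to a measured lamination having $c$ as its only leaf of infinite weight. In particular $[L_n]\to[c]$.
\item[(iv)] \textup{\cite[Theorem 1.4]{Baba17}} The projective classes of the bending laminations of $\PP_\rho$ are dense in $\PML$.
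\end{itemize}
\end{theorem}

\subsection{Admissible loops across a flip}
A statement of the following kind appears in \cite{Baba17} for the sequences of pleated surfaces used there.

\begin{proposition}\label{flip}
Let $\lam,\lam'\in\RR_\rho$ be equal or differ by a flip. If $C\cong(\tau,L)\in\PP_\rho$ and $|L|$ lies in a sufficiently small neighborhood of $\lam$, then every loop sufficiently close to $\lam'$ is isotopic to an admissible loop on $C$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{model} to $\lam$. Loops near $\lam$ are carried by $\mathcal T$, which settles the case $\lam'=\lam$.

Let $d$ be a flipped diagonal. Normalize the labels of a lift of $d$ to be $0$ and $\infty$. The other two labels $v,v'$ of its quadrilateral lie in $\C^*$, and they are distinct since $\lam'$ is realizable. Choose a function
$$\varphi(z)=\log|z|+h(\arg z)$$
with $\varphi(v)\ne\varphi(v')$, where $h$ is $C^1$-small and is constant near $\arg v$ and near $\arg v'$. Say $\varphi(v)<\varphi(v')$, and fix $r$ and $r'$ with $\varphi(v)<r<r'<\varphi(v')$.

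In the ideal triangle with vertices $0,\infty,v$, the side from $0$ to $\infty$ is a ray, and the altitude from $v$ lies on the circle $|z|=|v|$. So the level curve of $\varphi$ through $v$ runs inside the triangle to that side. Hence $v$ is joined inside the triangle to the point of that side where $\varphi=r$, by an arc that otherwise lies in $\{\varphi<r\}$. There is a similar arc from $v'$ in $\{\varphi>r'\}$.

If $\mathcal T$ is thin enough, we can take these arcs in the two trigons, running from their cusps to the horizontal edges along $d$. The circles at the two cusps bound small disks about $v$ and $v'$. These disks lie in $\{\varphi<r\}$ and in $\{\varphi>r'\}$, and each trigon lies outside the disk at its cusp.

The branches between the two trigons form a rectangle that embeds in the universal cover of $\C^*$, with nearly radial horizontal edges. In this rectangle, join the two arcs by an arc along which $\varphi$ increases strictly from $r$ to $r'$. We obtain an arc $\delta$ from cusp to cusp that represents the new diagonal. The developing map embeds $\delta$ properly in the round cylinder between the two cusp circles. After smoothing, the same is true for nearby parallel copies of $\delta$.

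A loop close to $\lam'$ is isotopic to a loop made of such copies and of paths in $\mathcal T$ transversal to the circular foliation. A lift of this loop passes injectively through a sequence of round cylinders, and consecutive cylinders lie on opposite sides of their common circle. The cylinders therefore have disjoint interiors. So the lift is embedded and its holonomy is loxodromic.
\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{B}}
Fix $C\cong(\tau,L)\in\PP_\rho$. Call $\lam\in\RR_\rho$ \emph{accessible} if it is a limit of loops, each of which is admissible on some descendant of $C$.

\begin{proposition}\label{access}
Every $\lam\in\RR_\rho$ is accessible, and it is a limit of supports of bending laminations of descendants of $C$. Moreover, on some descendant all loops near $\lam$ are isotopic to admissible loops.
\end{proposition}

\begin{proof}
Let $\lam$ be accessible, through loops $c_i\to\lam$. Graft many times along $c_i$. By Theorem \ref{baba}(iii), we obtain descendants with bending laminations $L_i$ such that $c_i$ lies in the $(1/i)$-neighborhood of $|L_i|$. Since $\lam$ is maximal, $|L_i|\to\lam$.

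By Proposition \ref{flip}, all loops near $\lam$ are admissible, up to isotopy, on one of these descendants. The same holds near any $\lam'\in\RR_\rho$ that differs from $\lam$ by a flip. So the set of accessible laminations is open and invariant under flips. It is closed by definition. Its indicator function is therefore a coloring.

A complete lamination containing $|L|$ is realized by the pleated surface of $C$. It is accessible, by Proposition \ref{flip} applied to $C$ itself. By Theorem \ref{Cthm}, every member of $\RR_\rho$ is accessible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $C'\cong(\tau',L')$, and choose a complete lamination $\lam'\supset|L'|$. Then $\lam'\in\RR_\rho$. By Proposition \ref{access}, there are descendants $C_i\cong(\tau_i,L_i)$ of $C$ with $|L_i|\to\lam'$. The angles at which $L_i$ crosses $L'$ tend to zero uniformly. By Theorem \ref{baba}(i) applied to $C'$, we have $\Gr_M(C')=\Gr_{M'}(C_i)$ for large $i$ and some admissible weighted multiloops $M$ and $M'$. The right-hand side is a descendant of $C$.
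\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $L'\ne\emptyset$ be the bending lamination of a structure in $\PP_\rho$. Choose loops $c_i$ that converge to $[L']$ in $\PML$ and to a complete lamination $\lam'\supset|L'|$ in the Hausdorff topology. By Proposition \ref{access}, for large $i$ the loop $c_i$ is admissible on a descendant of $C$.

By Theorem \ref{baba}(iii) and (iv), the bending laminations of the descendants of $C$ are therefore dense in $\PML$. Let $U$ be the union of the punctured neighborhoods that Theorem \ref{baba}(ii) attaches to these descendants. It is open and dense, and every structure in $\PP_\rho$ with bending lamination in $U$ is a descendant of $C$.
\end{proof}

\end{document}
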